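\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\T{\mathbb T}
\newcommand\cF{\mathcal F}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\newcommand\fM{\mathfrak M}
\newcommand\Ch{\operatorname{Ch}}
\newcommand\Av{\operatorname{Av}}
\newcommand\Hilb{\operatorname{Hilb}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\ord{\operatorname{ord}}
\newcommand\vol{\operatorname{vol}}
\newcommand\red{\mathrm{red}}
\newcommand\git{/\!\!/}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
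\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title{Weighted projective embeddings, K-stability\\ and GIT constructions of moduli of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniformly K-stable polarised variety is Chow and Hilbert stable once it is embedded in a weighted projective space by several widely spaced powers of its polarisation. In ordinary projective space this fails because of singularities.

It follows that the Koll\'ar--Shepherd-Barron moduli space of stable varieties is, in every dimension, the GIT quotient of a closed subscheme of a Hilbert scheme for an ample Pl\"ucker linearisation. For Fano varieties the same GIT problem admits only K-semistable limits, and it reproduces the K-moduli stack exactly when the higher Futaki invariants vanish.

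The main tool is a Riemann--Roch inequality with sharp second term for arbitrary linear systems, proved by reduction modulo $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

The moduli space of stable curves can be built by embedding curves pluricanonically and taking a Geometric Invariant Theory (GIT) quotient of the resulting Chow or Hilbert scheme \cite{Mu}. It is an old problem to do the same in higher dimensions. For smooth varieties the method works well. Gieseker \cite{Gi} proved asymptotic stability for surfaces of general type, and Donaldson \cite{Do} proved it for constant scalar curvature K\"ahler manifolds with discrete automorphism group.

The difficulty lies with singular limits. A point of multiplicity greater than $(n+1)!$ makes an $n$-dimensional variety asymptotically Chow unstable \cite{Mu}. Such points occur on the stable varieties of the minimal model programme \cite{SB}, and on K-stable K\"ahler--Einstein orbifolds \cite{Od12}. Wang and Xu \cite{WX} deduced that some families of canonically polarised manifolds have no asymptotically Chow semistable limit. The compact moduli spaces of canonically polarised varieties \cite{Ko23} and of Fano varieties \cite{Xu} were accordingly constructed without GIT.

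Ross and Thomas \cite{RT} introduced a different GIT problem. They embed a polarised orbifold in a \emph{weighted} projective space using several powers of the polarisation, divide by a product of general linear groups, and observe that the linearisation may be twisted by a character. They ask which objects appear in the resulting compactification, and whether their singularities are those of birational geometry.

The powers used in \cite{RT} are consecutive. We show that if they are instead taken far apart then the obstruction from singularities disappears. Fix integers $1=k_0<k_1<\dots<k_\ell$, each dividing the next, and consider
\begin{equation}\label{embed}
X\hookrightarrow\PP:=\PP\Big(\bigoplus_{j=0}^\ell H^0(X,L^{k_j})^*\Big),
\end{equation}
where the $j$th summand has weight $k_j$. Let $G$ be the product of the general linear groups of the summands, modulo the $\C^*$ defining $\PP$. We linearise its action on $\Hilb(\PP)$ by a Pl\"ucker line bundle twisted by an explicit character, which depends on one rational parameter $\epsilon>0$; see \eqref{mu}. We write $1\ll k_1\ll\dots\ll k_\ell$ to mean that each $k_j$ exceeds a bound depending on the earlier choices.

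\begin{thm}\label{thmA}
Let $(X,L)$ be uniformly K-stable, and replace $L$ by a sufficiently large power. For every small $\epsilon>0$ there is an $\ell$ such that, for $1\ll k_1\ll\dots\ll k_\ell$, the embedding \eqref{embed} is Chow stable, and is Hilbert stable in all large degrees. The choices can be made uniformly in a bounded family with a common stability constant.
\end{thm}

Here $X$ is any normal variety with $K_X$ $\Q$-Cartier, or a possibly reducible semi-log-canonical (slc) variety as in Definition \ref{Kst}. The estimate we prove in fact characterises uniform K-stability (Remark \ref{converse}).

Since the theorem applies to the singular limits, it determines the GIT compactification.

\begin{thm}\label{thmB}
Let $\fM$ be a connected component of the moduli stack of KSB stable varieties, polarised by $L=rK_X$ with $r$ large and divisible. Choose the data as in Theorem \ref{thmA}, and let $\mathcal H\subset\Hilb(\PP)$ be the scheme-theoretic closure of the locus of embedded members of $\fM$. Then
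\[\mathcal H^{ss}=\mathcal H^s\qquad\text{and}\qquad[\mathcal H^{ss}/G]\cong\fM.\]
In particular the KSB moduli space is $\mathcal H\git G$.
\end{thm}

The proof uses boundedness and properness of $\fM$ \cite{HMX,HX,Ko23}, but not projectivity. So it also gives a new proof of the projectivity theorem of Koll\'ar and Fujino \cite{Ko90,Fuj}.

Fano varieties can have continuous automorphisms. The higher Futaki invariants \cite{Fut} then obstruct Chow stability, even for K\"ahler--Einstein manifolds \cite{OSY}. In the weighted setting they are the only obstruction.

\begin{thm}\label{thmC}
Let $\fM$ be a connected component of the moduli stack of K-semistable $\Q$-Fano varieties, with K-moduli space $\mathbf M$, polarised by $L=-rK_X$ with $r$ large and divisible. Choose $\epsilon$, $\ell$, the $k_j$ and the Hilbert degree in the same order as above, and define $\mathcal H$ as before.

Then $[\mathcal H^{ss}/G]$ is an open substack of $\fM$. The induced projective morphism $\mathcal H\git G\to\mathbf M$ is an isomorphism over the open set of K-polystable varieties whose higher Futaki invariants vanish, which contains the K-stable locus. We have $[\mathcal H^{ss}/G]=\fM$ if and only if these invariants vanish for every K-polystable member of $\fM$.
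\end{thm}

The proofs are algebraic, and rest on three observations.
\begin{itemize}
\item The Chow weight of a fixed degeneration tends to its Donaldson--Futaki invariant, but we need a bound for all degenerations at once. This comes from a Riemann--Roch inequality for linear systems with arbitrary base locus (Section \ref{sec:RR}). It is of the type studied in \cite{KM,YZ}, but its second term is the one predicted by Riemann--Roch.
\item Near the singularities this inequality loses a term at each level $k_j$. When the levels are far apart the losses telescope. The \emph{average} of the Chow weights is therefore bounded below by the Mabuchi functional, up to a small multiple of the sup norm (Section \ref{sec:av}).
\item The lowest level $k_0=1$ contributes a positive multiple of the sup norm, which absorbs this error (Section \ref{sec:main}). A degeneration concentrated near a singular point, as in Mumford's examples, has a large positive weight at that level.
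\end{itemize}
In Section \ref{sec:main} we perturb a test configuration by a small multiple of its canonical divisor. This idea appears in work of Li--Xu \cite{LX} and Darvas--Zhang \cite{DZ}, and it serves the purpose of Trusiani's regularisation theorem \cite{Tr}. The use of basis type divisors with small coefficient in Section \ref{sec:fano} is close to work of Abban--Hattori \cite{AH}. Weighted embeddings of stable varieties were studied without GIT in \cite{AbH}.

\subsection{Extensions}

\noindent\textbf{Pairs.} We treat varieties without boundary, so our results cover orbifolds only when there are no stabilisers in codimension one. We expect the general case to follow on adding the Chow point of the boundary to the linearisation, but do not prove this.

\smallskip\noindent\textbf{Fewer weights.} Our $\ell$ is large, and the bounds on the $k_j$ depend on resolutions of singularities. We do not know the least number of weights for which Theorem \ref{thmB} holds. By \cite{WX}, one large weight is not enough.

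\section{Stability in weighted projective space}

We work over $\C$. Throughout, $X$ is connected, reduced and projective of pure dimension $n\ge1$. After passing to a power, $L$ is very ample, its positive powers have no higher cohomology, and its section ring is generated in degree one. Put
\[R_m=H^0(X,L^m),\qquad h(m)=\dim R_m,\qquad V=L^n,\qquad d=n+1.\]

\subsection{The GIT problem}

Let $W_j$ be a vector space of dimension $h(k_j)$, placed in degree $k_j$, so that $\PP=\operatorname{Proj}\operatorname{Sym}(\oplus_jW_j)$. Isomorphisms $W_j\cong R_{k_j}$ give the embedding \eqref{embed}. Since the weights form a chain under divisibility, $\mathcal O_\PP(k_\ell)$ is very ample. For large $m$ divisible by $k_\ell$, the Hilbert scheme embeds in the Grassmannian of $h(m)$-dimensional quotients of $H^0(\mathcal O_\PP(m))$.

A one parameter subgroup $\lambda$ is given by bases $s_{ji}$ of the $W_j$ and weights $\lambda_{ji}$. We allow rational weights. Write
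\[\bar\lambda_j=\frac{1}{k_jh(k_j)}\sum_i\lambda_{ji},\qquad
|\lambda|=\max_{j,i}\frac{\lambda_{ji}}{k_j}-\min_{j,i}\frac{\lambda_{ji}}{k_j}.\]
Thus $\lambda$ is trivial in $G$ exactly when $|\lambda|=0$. Let $w_m(\lambda)$ be the largest total weight of a monomial basis of $R_m$, and let $E(\lambda)=\lim w_m(\lambda)/(mh(m))$. Set $a_0=2\epsilon$ and $a_j=2k_j/\ell$ for $j\ge1$, and define
\begin{equation}\label{mu}
\mu_m(\lambda)=\sum_ja_j\Big(\frac{w_m(\lambda)}{mh(m)}-\bar\lambda_j\Big),\qquad
\mu(\lambda)=\sum_ja_j\big(E(\lambda)-\bar\lambda_j\big).
\end{equation}
These are the Hilbert--Mumford weights for positive multiples of the Pl\"ucker and Chow line bundles, twisted by a rational character of $\prod GL(W_j)$. The $a_j$ play the role of the constants $c_i$ in \cite{RT}. So $X$ is \emph{Hilbert stable in degree $m$}, or \emph{Chow stable}, if $\mu_m$, or $\mu$, is positive whenever $|\lambda|>0$.

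\begin{lem}\label{hilbchow}
For fixed weights and Hilbert polynomial, $|\mu_m(\lambda)-\mu(\lambda)|\le C|\lambda|/m$ for $m\gg0$, uniformly in $X$ and $\lambda$.
\end{lem}

\begin{proof}
Translate so that the least weight is zero. Then $0\le w_m(\lambda)\le mh(m)|\lambda|$. Beyond a bound depending only on the Hilbert polynomial, $w_m(\lambda)$ is a polynomial in $m$ of degree at most $d$. Interpolating at $d+1$ fixed values of $m$ bounds its coefficients by $C|\lambda|$.
\end{proof}

\subsection{Potentials}

We recall some standard facts about test configurations, in the language of \cite{BHJ}. Let $v$ range over the real valuations, trivial on $\C$, of the function fields of all subvarieties of $X$. A \emph{potential} is a function
\[\phi(v)=\max_i\frac{x_i-v(s_i)}{m_i},\]
where $x_i\in\Q$ and the finitely many nonzero sections $s_i\in R_{m_i}$ have no common zero. Put $\norm\phi_\infty=\sup\phi-\inf\phi$.

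Let $X'$ be a resolution of a component, or of any subvariety, of $X$. A \emph{model} is a smooth projective $\C^*$-equivariant modification $\cY\to X'\times\PP^1$ which is an isomorphism away from $t=0$. Let $F$ be the class of a fibre over $\PP^1$. We suppress pullbacks. A component $\Gamma$ of $\cY_0$, of multiplicity $b_\Gamma$, gives a valuation $v_\Gamma=b_\Gamma^{-1}\ord_\Gamma$ on $X'$.

We say $\phi$ is \emph{determined} on $\cY$ if, for $m$ divisible, the $(s_it^{-x_i})^{m/m_i}$ generate an invertible sheaf near $\cY_0$. We then also write $\phi$ for the $\Q$-divisor
\[L+\sum_\Gamma b_\Gamma\,\phi(v_\Gamma)\,\Gamma.\]
If $\phi\ge0$ this divisor is semiample, and $L\le\phi\le L+(\sup\phi)F$. Intersection numbers on $X$ are sums over its components. Define
\[E(\phi)=\frac{\phi^{d}}{dV},\qquad\norm\phi_1=\frac1V\Big(L\cdot\phi^n-\frac nd\,\phi^d\Big).\]
For irreducible $X$, $\norm\phi_1$ is the functional $I-J$ of \cite[Section 7]{BHJ}. It lies between $J/n$ and $nJ$, where $J=\sup\phi-E(\phi)$.

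A potential filters $R_m$ by
\[\cF^xR_m=\{s:\ v(s)+m\phi(v)\ge x\text{ for all }v\}.\]
If $x\ge0$ is an integer and $s\in\cF^xR_m$, then $st^{-x}$ is a section of $\lfloor m\phi\rfloor$ on $\cY$. Let $E_m(\phi)$ be $1/m$ times the mean of the jumping numbers of this filtration, so that $E_m(\phi)\to E(\phi)$. The \emph{Chow weights} and their average are
\[\Ch_m(\phi)=2m\big(E(\phi)-E_m(\phi)\big),\qquad\Av(\phi)=\frac1\ell\sum_{j=1}^\ell\Ch_{k_j}(\phi).\]

A one parameter subgroup $\lambda$ has the potential $\phi=\max(\lambda_{ji}-v(s_{ji}))/k_j$. We have $E(\phi)=E(\lambda)$ and $\bar\lambda_j\le E_{k_j}(\phi)$, so
\begin{equation}\label{muav}
\mu(\lambda)\ \ge\ 2\epsilon\big(E(\phi)-\bar\lambda_0\big)+\Av(\phi)\ \ge\ \epsilon\Ch_1(\phi)+\Av(\phi).
\end{equation}
These quantities are unchanged by translating the weights, and are homogeneous under scaling them.

Finally, $\sup\phi=\max\lambda_{ji}/k_j$. Comparing both $E(\phi)$ and $\bar\lambda_j$ with this number gives $\mu(\lambda)\ge c_1|\lambda|-C_1\norm\phi_\infty$ for positive constants $c_1,C_1$. Together with Lemma \ref{hilbchow} this shows that for each $c>0$ there is a $c'>0$ with
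\begin{equation}\label{reduce}
\mu(\lambda)\ge c\norm\phi_\infty\quad\Longrightarrow\quad\mu(\lambda),\,\mu_m(\lambda)\ge c'|\lambda|\quad\text{for }m\gg0,
\end{equation}
uniformly in $X$ and $\lambda$.

\subsection{K-stability}

From now on $X$ is slc. Let $X_a$ be the components of its normalisation, with conductors $D_a$ and volumes $V_a$. Put $\bar S=-nK_X\cdot L^{n-1}/V$, so that
\begin{equation}\label{hk}
h(k)=\frac{Vk^n}{n!}\Big(1+\frac{\bar S}{2k}+O(k^{-2})\Big).
\end{equation}
For a normal ample test configuration $(\cX,\chi)$ of $(X_a,L)$, compactified over $\PP^1$, let $\mathcal D$ be the closure of $D_a\times\C^*$ and set $K^{\log}_\cX=K_{\cX/\PP^1}+\mathcal D+\cX_{0,\red}-\cX_0$.

\begin{defn}\label{Kst}
$(X,L)$ is \emph{uniformly K-stable} with constant $\gamma>0$ if, for every $a$, we have $-n(K_{X_a}+D_a)\cdot L^{n-1}=\bar SV_a$ and all such test configurations satisfy
\begin{equation}\label{Kineq}
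K^{\log}_\cX\cdot\chi^n+\frac{\bar S}d\chi^d\ \ge\ \gamma\Big(L\cdot\chi^n-\frac nd\chi^d\Big).
\end{equation}
\end{defn}

For normal $X$ this is the usual notion \cite{BHJ}, and it forces $X$ to be log canonical \cite{Od13}. Replacing $L$ by $L^r$ replaces $\gamma$ by $\gamma/r$.

\begin{example}\label{KSB}
Suppose $X$ is slc and $L=rK_X$. On a model dominating $X_a\times\PP^1$, the divisor $K^{\log}-(K_{X_a}+D_a)$ is effective, since its coefficients are log discrepancies. As $\bar S=-n/r$, inequality \eqref{Kineq} holds with $\gamma=1/r$; compare \cite{Od12,BHJ}.
\end{example}

\section{A Riemann--Roch inequality}\label{sec:RR}

We begin with a crude estimate, valid in any characteristic. We use the Khovanskii--Teissier inequality $P\cdot Q^{e-1}\ge(P^e)^{1/e}(Q^e)^{(e-1)/e}$ for nef classes on a variety of dimension $e$ \cite[Section 1.6]{La}. We write $x_+=\max(x,0)$.

\begin{lem}\label{crude}
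Let $Y$ be a projective variety of dimension $e$, and let $H$ be a free divisor which maps $Y$ birationally to its image. Let $M$ be a nef $\Q$-divisor and $N$ a Cartier divisor.
\begin{itemize}
\item[(a)] If $M-N$ is $\Q$-linearly equivalent to an effective divisor, then $e!\,h^0(N)\le(M+eH)^e$.
\item[(b)] If $M$ is big, then $e!\,h^0(N)\le\big((N+eH)\cdot M^{e-1}\big)_+^e\big/(M^e)^{e-1}$.
\end{itemize}
\end{lem}

\begin{proof}
Assume $h^0(N)>0$, and pass to a normal blowup on which $|N|$ has free moving part $P$. At a general point, choose local coordinates which are ratios of sections of $H$, and form Okounkov bodies for the corresponding flag \cite{LM}.

The body of $eH$ contains the unit cube. The sections of $P$ have $h^0(P)\ge h^0(N)$ distinct valuation vectors, and the translates of the cube by these vectors lie in the body of $P+eH$. Hence $e!\,h^0(N)\le(P+eH)^e$. Now (a) follows from monotonicity of the volume, and (b) from the Khovanskii--Teissier inequality.
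\end{proof}

\begin{thm}\label{RR}
Let $Y\to Z$ be a birational morphism of smooth complex projective varieties of dimension $d\ge2$. Let $H_0$ be very ample on $Z$, and put $B=(d+1)H_0$. Let $M$ be a big semiample $\Q$-divisor on $Y$, and let $N\le M$ be an integral divisor. Then $K_Z+2B$ is free and
\[d!\,h^0(Y,N)\ \le\ \frac{\big((N-K_Z-B)\cdot M^{d-1}\big)_+^d}{(M^d)^{d-1}}+\frac d2\,(K_Z+2B)\cdot(M+B)^{d-1}.\]
\end{thm}

When $N=M$ is large, the terms linear in $B$ cancel. The bound becomes $M^d-\frac d2K_Z\cdot M^{d-1}$ plus lower order terms, and nothing in it depends on $Y$.

\begin{proof}
Let $H=2H_0$, and let $f\colon Z\to\PP^d$ be the finite map given by general sections $x_0,\dots,x_d$ of $H$. Its ramification divisor $R\sim K_Z+2B$ is the locus where $d+1$ general sections of the globally generated bundle of $1$-jets of $H$ are dependent. So $R$ is reduced, meaning that $f$ is simply ramified along each component, and $R$ can be chosen to miss any finite set.

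In particular $|R|$ is free. We may also assume that the pullback of $R$ to $Y$ is its strict transform and has no component in common with $M-N$. Write $R=\sum R_i$ on $Y$, and put $N'=N+B$ and $M'=M+B$.

\step1 The function $u(j)=h^0(N+jH_0)$ is nondecreasing and convex on $\mathbb Z$. Indeed two general sections of $H_0$ give an exact sequence
\[0\to H^0(N+(j-1)H_0)\to H^0(N+jH_0)^{\oplus2}\to H^0(N+(j+1)H_0).\]

\step2 Spread out all the data and reduce to an algebraically closed field of large characteristic $p$. The properties listed above persist, and $f$ and its restrictions to the $R_i$ are separable. Consider the $p^d$ tuples $a\in\{0,\dots,p-1\}^{d+1}$ whose sum $|a|$ is divisible by $p$, and set
\[U=\sum_ax^a\cdot\Big\{s^p:\ s\in H^0\big(N'-\tfrac{|a|}pH\big)\Big\}\ \subset\ H^0(pN').\]
The $x_i/x_0$ form a $p$-basis of the function field, so the sum is direct. By semicontinuity, $\dim U\ge\sum_au(d+1-2|a|/p)$. The mean of $d+1-2|a|/p$ over all $a$ is $(d+1)/p>0$. So Step 1 gives
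\[\dim U\ge p^du(0).\]

\step3 No element of $U$ vanishes along any $R_i$ to an odd order less than $p$. To see this, complete the local ring of $Y$ at the generic point of $R_i$. After an unramified extension it has the form $\kappa[[z]]$, with the local ring of $\PP^d$ mapping into $\kappa[[z^2]]$.

Trivialise $pN'$ by the $p$th power of a local generator of $N'$. An element of $U$ is then a sum of terms $gs^p$, with $g$ a regular function from $\PP^d$ and $s$ regular on $Y$. It therefore lies in $\kappa[[z^2,z^p]]$, which proves the claim.

\step4 Filter $U$ by the subspaces $U\cap H^0(pN'-jR)$ for $0\le j\le p-1$. By Step 3 at most $(p-1)/2$ of the successive quotients are nonzero. Each embeds in $\oplus_iH^0(R_i,pN'-jR)$. On $R_i$ the divisor $pM'-(pN'-jR)$ is $\Q$-linearly equivalent to an effective one, so Lemma \ref{crude}(a) gives
\[p^du(0)\ \le\ h^0\big(pN'-(p-1)R\big)+\frac{p-1}2\cdot\frac{R\cdot(pM'+(d-1)H)^{d-1}}{(d-1)!}.\]
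Bound the first term on the right by Lemma \ref{crude}(b), multiply by $d!/p^d$, and let $p\to\infty$. The intersection numbers do not depend on $p$, and $N'-R\sim N-K_Z-B$, so the result follows.
\end{proof}

\section{Averages of Chow weights}\label{sec:av}

Let $(X,L)$ range over a bounded family of slc varieties. Choose log resolutions $X_a'\to X_a$ of the pairs $(X_a,D_a)$, also in a bounded family. Let $\Delta$ be the reduced divisor on $X'_a$ consisting of the strict transform of $D_a$ and all exceptional divisors. Let $\Sigma\subset X$ be the reduced image of all these divisors. Constants $C$ depend only on the family.

Fix an integer $\tau\ge1$, and call a potential \emph{normalised} if $\tau\le\phi\le2\tau$. On each $X_a$ we then have $d\tau V_a\le\phi^d\le2d\tau V_a$ and $0\le L\cdot\phi^n\le\phi^d$.

Let $W$ be a component of $X$ or of $\Sigma$, of dimension $e$. Applying Lemma \ref{crude}(a) on a model of $W$, with $H=L+F$, gives
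\begin{equation}\label{weak}
\sum_{x\in\mathbb Z_{\ge0}}\dim\big(\cF^xR_m|_W\big)\ \le\ \frac{m^{e+1}(\phi|_W)^{e+1}}{(e+1)!}+C\tau m^e.
\end{equation}
Since
\begin{equation}\label{count}
mh(m)E_m(\phi)\le\sum_{x\in\mathbb Z_{\ge0}}\dim\cF^xR_m,
\end{equation}
it follows that for all $m$ and all normalised $\phi$,
\begin{equation}\label{lower}
\Ch_m(\phi)\ge-C\tau.
\end{equation}

Next we approximate $\phi$ from below by a potential from a bounded family. Choose a basis $s_i$ of $R_{k_1}$ adapted to the filtration, with jumping numbers $x_i\in[k_1\tau,2k_1\tau]$, and put
\[\psi=\max_i\frac{\lfloor x_i\rfloor-v(s_i)}{k_1}.\]
Then $\psi$ is normalised, $\psi\le\phi$, and $E_{k_1}(\psi)\ge E_{k_1}(\phi)-1/k_1$. Applying \eqref{lower} to $\psi$ gives
\begin{equation}\label{close}
0\le E(\phi)-E(\psi)\le\frac{\frac12\Ch_{k_1}(\phi)+C\tau}{k_1}.
\end{equation}

Call a model $\cZ$ of $X'_a$ \emph{admissible} if $\psi$ is determined on it and $\Delta_\cZ+\cZ_{0,\red}$ has simple normal crossings, where $\Delta_\cZ$ is the strict transform of $\Delta\times\PP^1$. Put $K^{\log}_\cZ=K_{\cZ/\PP^1}+\Delta_\cZ+\cZ_{0,\red}-\cZ_0$. Define
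\[\mathcal M_\psi(\phi)=\inf\ \frac1V\sum_aK^{\log}_{\cZ_a}\cdot\phi^n+\bar SE(\phi),\]
where the infimum is over admissible models $\cZ_a$. This is the non-Archimedean Mabuchi functional of $\phi$, except that the canonical divisor is taken on a model of $\psi$.

\begin{thm}\label{average}
Given $\eta>0$, there are $\tau\ge1/\eta$ and $\ell$ such that the following holds for $1\ll k_1\ll\dots\ll k_\ell$. Every normalised $\phi$ satisfies either $\Av(\phi)\ge\tau$, or both
\[E(\phi)-E(\psi)\le\eta\tau\qquad\text{and}\qquad\Av(\phi)\ge\mathcal M_\psi(\phi)-\eta\tau.\]
\end{thm}

\begin{proof}
Suppose $\Av(\phi)<\tau$. By \eqref{lower} we have $\Ch_{k_1}(\phi)\le C\ell\tau$. So \eqref{close} gives the first inequality once $k_1$ is large.

For a positive integer $q$, define a divisor on any model $\cY$ by
\[\Delta_q=\Delta_\cY+\sum_\Gamma b_\Gamma\big(v_\Gamma(\Delta)-q\big)_+\Gamma.\]
This is the total transform of $\Delta$ minus the divisor of the ideal $(I_\Delta,t^q)$. It decreases with $q$. A fixed multiple of $L$ minus $\Delta$ is effective on $X'_a$, so
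\begin{equation}\label{tail}
0\le\Delta_q\cdot\phi^n\le C\tau.
\end{equation}
These numbers do not depend on the model $\cY$ determining $\phi$. We fix $j\ge2$, write $k=k_j$ and $q=k_{j-1}\tau$, and estimate $\Ch_k(\phi)$.

\step1 \emph{Choice of model.} Choose admissible models $\cZ$ on which $(I_\Delta,t^q)$ is invertible, and models $\cY\to\cZ$ determining $\phi$. Then $\Delta_q$ is pulled back from $\cZ$, where it is at least $\Delta_\cZ$. Hence on $\cY$,
\begin{equation}\label{Klog}
K^{\log}_\cZ\le K_{\cZ/\PP^1}+\Delta_q.
\end{equation}
The data defining $\psi$ are a basis of $R_{k_1}$ and a bounded set of integers, so they vary in a bounded family. By equivariant resolution and Noetherian induction, $\cZ$ and a very ample divisor $H_0$ on it can be chosen in a bounded family too.

Since $\phi\le L+2\tau F$, all intersection numbers of $\phi$ with the nef divisors $B$ and $K_\cZ+2B$ of Theorem \ref{RR} are bounded. The constants in $O(\,\cdot\,)$ below may thus depend on $\tau,k_1,q$, but not on $k$, $X$ or $\phi$.

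\step2 \emph{Sections vanishing on $\Sigma$.} Let $0\ne s\in\cF^xR_k$ vanish on $\Sigma$, with $x\ge0$ an integer. Then $s$ vanishes on $\Delta$, and $x\le2k\tau$. So for $v=v_\Gamma$,
\[v(s)-x+k\phi(v)\ \ge\ \max\big(0,\ v(\Delta)-2k\tau+k\tau\big).\]
Thus $st^{-x}$ is a section of $N=\lfloor k\phi\rfloor-\Delta_{k\tau}$. Apply Theorem \ref{RR} on each component with $M=k\phi$, and expand in $k$, using \eqref{tail} and $\phi^d\ge d\tau V_a$. These sections contribute at most
\[\frac{k^d\phi^d}{d!}-\frac{k^n}{n!}\Big(\Delta_{k\tau}+\frac12K_\cZ\Big)\cdot\phi^n+O(k^{n-1})\]
to the right side of \eqref{count}.

\step3 \emph{Restrictions to $\Sigma$.} We bound these by \eqref{weak}. Components of $\Sigma$ of codimension at least two contribute $O(k^{n-1})$. The other components form the double locus of $X$, which the conductor covers with degree two. The exceptional components of $\Delta_\cY$ have zero intersection with $\phi^n$, because on them $\phi$ is pulled back from a variety of dimension less than $n$. So the total contribution is at most
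\[\frac{k^n}{2\,n!}\,\Delta_\cY\cdot\phi^n+O(k^{n-1}).\]

\step4 \emph{Summing.} Add the two contributions, and use $K_\cZ=K_{\cZ/\PP^1}-2F$ and $\Delta_\cY\le\Delta_{k\tau}$. We obtain
\[kh(k)E_k(\phi)\le\frac{k^d\phi^d}{d!}-\frac{k^n}{2\,n!}\Big[\big(K_{\cZ/\PP^1}+\Delta_{k\tau}\big)\cdot\phi^n-2V\Big]+O(k^{n-1}).\]
By \eqref{hk} this rearranges to
\[\Ch_k(\phi)\ge\frac1V\big(K_{\cZ/\PP^1}+\Delta_{k\tau}\big)\cdot\phi^n+\bar SE(\phi)-2-O(k^{-1}).\]
So for $k_j$ large, \eqref{Klog} gives
\[\Ch_{k_j}(\phi)\ \ge\ \mathcal M_\psi(\phi)-\frac1V\big(\Delta_{k_{j-1}\tau}-\Delta_{k_j\tau}\big)\cdot\phi^n-3.\]
The middle terms telescope, and by \eqref{tail} their sum over $j$ is at most $C\tau$. Using \eqref{lower} for $j=1$, we find
\[\Av(\phi)\ge\Big(1-\frac1\ell\Big)\mathcal M_\psi(\phi)-\frac{C\tau}\ell-3.\]
As $\Av(\phi)<\tau$, this forces $\mathcal M_\psi(\phi)\le C\tau$. Hence $\Av(\phi)\ge\mathcal M_\psi(\phi)-C\tau/\ell-3$, with $C$ independent of $\tau$ and $\ell$. Take $\tau$ and $\ell$ to be large multiples of $1/\eta$.
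\end{proof}

\section{K-stability implies weighted stability}\label{sec:main}

\subsection{Bounding the Mabuchi functional}

We use the following theorem of Hacon and Xu \cite[Theorem 1.1]{HX}. Suppose a dlt pair, projective over a base, has a good minimal model over an open subset of the base, and every stratum of its non-klt locus meets the preimage of that subset. Then it has a good minimal model over the whole base.

\begin{prop}\label{MMP}
Suppose the members of the family are uniformly K-stable with constant $\gamma\le1$. Let $\psi\le\phi$ be normalised, with $E(\phi)-E(\psi)\le\eta\tau$ and $\eta$ small. Then
\[\mathcal M_\psi(\phi)\ge\gamma\norm\phi_1-C\eta^{1/4}\tau.\]
\end{prop}

\begin{proof}
The difference $\phi^d-\psi^d$ is nonnegative on each component, so is at most $C\eta\tau$ on each. We may therefore work on one $X_a$, with an admissible model $\cZ$. We must prove \eqref{Kineq} with $K^{\log}_\cZ$ and $\phi$ in place of $K^{\log}_\cX$ and $\chi$, up to an error $C\eta^{1/4}\tau$.

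Fix an integer $c$ such that $cL\pm(K_{X_a}+D_a)$ are ample. Put
\[\Lambda=cL-K_{X_a}-D_a,\qquad\Xi=K^{\log}_\cZ+\Lambda=cL+\Theta.\]
Since $(X_a,D_a)$ is log canonical, $\Theta$ is effective, and it is exceptional over $X_a\times\PP^1$. The numbers $\Lambda\cdot\phi^n$, $L\cdot\phi^n$ and $\phi^d$ lie in $[0,C\tau]$. So there is nothing to prove unless $0\le\Xi\cdot\phi^n\le C\tau$, which we now assume. Choose a rational number $s$ between $\sqrt\eta$ and $2\sqrt\eta$.

\step1 \emph{The divisor $\psi+s\Xi$ has an ample model over $\C=\PP^1\setminus\{\infty\}$.} Take a general effective $\Q$-divisor $A$, with small coefficients, in the semiample class $\psi/s+\Lambda$. For small rational $\delta>0$ we have, over $\C$,
\[\psi+s\Xi\ \sim_\Q\ s\big(K_\cZ+\Delta_\cZ+\cZ_{0,\red}-\delta\cZ_0+A\big).\]
The pair on the right is dlt, its non-klt locus is $\Delta_\cZ$, and no stratum of $\Delta_\cZ$ lies in $\cZ_0$. Over $\C^*$ it is a log resolution of the log canonical pair $(X_a\times\C^*,D_a+A)$, whose log canonical divisor is relatively ample. So it has a good minimal model over $\C^*$ \cite[Theorem 1.8]{Bi}, and the theorem of Hacon and Xu applies.

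The ample model is $\C^*$-equivariant. It is a normal ample test configuration $(\cX,Q)$ for $(X_a,(1+cs)L)$, which we compactify over $\PP^1$. The map $\cZ\dashrightarrow\cX$ extracts no divisor. On a common resolution,
\[\psi+scL\ \le\ Q\ \le\ \psi+s\Xi,\]
and the second difference is exceptional over $\cX$. The first inequality shows that $\chi=Q/(1+cs)$ is a nonnegative potential, so $Q$ is nef. We also have
\begin{equation}\label{orth}
Q^d=(\psi+s\Xi)\cdot Q^n,\qquad K^{\log}_\cX\cdot Q^n=K^{\log}_\cZ\cdot Q^n.
\end{equation}

\step2 \emph{Comparing $Q$ with $\phi$.} Let $\alpha,\beta,x$ be the $d$th roots of $\psi^d,\phi^d,Q^d$. The Khovanskii--Teissier inequality and $\psi\le\phi$ give
\[x\beta^n\le Q\cdot\phi^n\le\beta^d+s\,\Xi\cdot\phi^n.\]
In particular $\alpha\le x\le(1+Cs)\beta$, so the three volumes differ by at most $Cs\tau$. Using the same inequality and \eqref{orth},
\[s\,\Xi\cdot Q^n=x^d-\psi\cdot Q^n\le x^n(x-\alpha)\le s\,(x/\beta)^n\,\Xi\cdot\phi^n+x^n(\beta-\alpha).\]
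Since $x^n(\beta-\alpha)\le C\eta\tau$, we obtain
\begin{equation}\label{Xi}
0\le\Xi\cdot Q^n\le\Xi\cdot\phi^n+Cs\tau.
\end{equation}

\step3 \emph{The remaining terms.} Let $P$ be $\phi$ or $Q$, and let $A'$ be $L$ or $\Lambda$. Then $A'\cdot\psi^n\le A'\cdot P^n\le CP^d$. For small rational $\sigma>0$, Siu's inequality \cite[Theorem 2.2.15]{La} and Lemma \ref{crude}(b) give
\[\psi^d-d\sigma A'\cdot\psi^n\le\vol(\psi-\sigma A')\le\vol(P-\sigma A')\le P^d-d\sigma A'\cdot P^n+C\sigma^2\tau.\]
Taking $\sigma$ close to $\sqrt s$ shows that $A'\cdot(P^n-\psi^n)\le C\sqrt s\,\tau$. Hence
\[|A'\cdot Q^n-A'\cdot\phi^n|\le C\sqrt s\,\tau.\]

Now apply \eqref{Kineq} to $(\cX,\chi)$. Every term is bounded by $C\tau$, so replacing $\chi$ by $Q$ costs $Cs\tau$. Write $K^{\log}_\cZ=\Xi-\Lambda$. By \eqref{orth}, \eqref{Xi} and the last estimate, replacing $Q$ by $\phi$ costs $C\sqrt s\,\tau\le C\eta^{1/4}\tau$.
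\end{proof}

\subsection{The lowest level}

\begin{lem}\label{bonus}
Suppose that the components have equal slopes, as in Definition \ref{Kst}. After replacing $L$ by a large power there is a $c>0$, uniform in the family, such that every potential satisfies
\[E(\phi)-E_1(\phi)\ge c\norm\phi_\infty-n\norm\phi_1.\]
\end{lem}

\begin{proof}
Let $Y$ be a nonempty proper union of components of $X$, and let $Y'$ be the union of the others, of volume $V_{Y'}$. Since $X$ is connected and $S_2$, they meet along a nonzero divisor $\Gamma$, where $X$ is generically nodal. Riemann--Roch on $Y'$ and the equality of slopes give
\[h^0(I_Y\otimes L^r)=\frac{V_{Y'}r^n}{n!}\Big(1+\frac{\bar S}{2r}\Big)-\frac{\Gamma\cdot L^{n-1}}{2(n-1)!}\,r^{n-1}+O(r^{n-2}).\]
Compare this with \eqref{hk}. After replacing $L$ by a large power, there is a $c$ with $0<c\le1/h(1)$ such that $h^0(I_Y\otimes L)/h(1)\le V_{Y'}/V-c$ for all $Y$.

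Let $m_a$ be the supremum of $\phi$ on $X_a$, and let $\inf\phi<x<\sup\phi$. The sections in $\cF^xR_1$ vanish on every component with $m_a<x$. They also vanish at the centre of any $v$ with $\phi(v)<x$, so they form a proper subspace. Whether or not some $m_a$ is less than $x$, it follows that
\[\frac{\dim\cF^xR_1}{h(1)}\le\sum_{m_a\ge x}\frac{V_a}V-c.\]
Integrating in $x$ gives $E_1(\phi)\le\sum_am_aV_a/V-c\norm\phi_\infty$. Finally $\sum_am_aV_a/V-E(\phi)\le n\norm\phi_1$, by the inequality $J\le n(I-J)$ on each component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Replace $L$ by a power as in Lemma \ref{bonus}. Let $\gamma$ be the stability constant, decreased if necessary so that $\gamma\le1/n$. Take $\epsilon\le\gamma/(4n)$. Choose $\eta$ so small that $\eta+C\eta^{1/4}\le\epsilon c$, with $C$ as in Proposition \ref{MMP}. Then choose $\tau$, $\ell$ and the $k_j$ by Theorem \ref{average}.

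Let $\lambda$ be a one parameter subgroup with potential $\phi$. If $\phi$ is not constant, scale and translate so that $\inf\phi=\tau$ and $\sup\phi=2\tau$. Since $\gamma\norm\phi_1\le\tau$, both alternatives of Theorem \ref{average} give
\[\Av(\phi)\ge\gamma\norm\phi_1-\epsilon c\norm\phi_\infty,\]
the second by Proposition \ref{MMP}. So \eqref{muav} and Lemma \ref{bonus} yield
\begin{equation}\label{final}
\mu(\lambda)\ \ge\ \frac\gamma2\norm\phi_1+\epsilon c\norm\phi_\infty.
\end{equation}
This also holds when $\phi$ is constant. The theorem now follows from \eqref{reduce}.
\end{proof}

\begin{rmk}\label{converse}
Let $X$ be normal, and let $\phi$ be the potential of an ample test configuration with reduced central fibre. For $k_1$ divisible enough, the jumping numbers of $\phi$ on the $R_{k_j}$ define a one parameter subgroup with potential $\phi$ for which \eqref{muav} is an equality. As $k_1\to\infty$, $\Av(\phi)$ tends to the Donaldson--Futaki invariant.

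Letting $\epsilon\to0$, we see that Chow semistability for all the data in Theorem \ref{thmA} implies K-semistability. In the same way \eqref{final} implies uniform K-stability, and so is equivalent to it.
\end{rmk}

\section{Applications to moduli}

\subsection{Stable varieties}

Let $\fM$ be an open substack of one of the stacks in Theorems \ref{thmB} and \ref{thmC}. Its objects are flat families satisfying Koll\'ar's condition, so a fixed power of the relative canonical sheaf gives a functorial polarisation $L$.

Let $\mathcal U\to\fM$ be the $G$-torsor of isomorphisms $W_j\cong R_{k_j}$ modulo $\C^*$. The equivariant map $\mathcal U\to\Hilb(\PP)$ is a monomorphism. Indeed the embedded family lies in the open set where some coordinate of weight one is nonzero. There $\mathcal O_\PP(1)$ is a line bundle, and restricting the coordinates recovers the isomorphisms. Let $\mathcal H$ be the scheme-theoretic image of $\mathcal U$.

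\begin{lem}\label{quot}
Suppose $\fM$ has a proper good moduli space, and that its closed points are Hilbert polystable. Then $\mathcal U\cong\mathcal H^{ss}$, so $\fM\cong[\mathcal H^{ss}/G]$.
\end{lem}

\begin{proof}
Every point of $\fM$ specialises to a closed point, and semistability is open. So we have a monomorphism $\fM\to[\mathcal H^{ss}/G]$ which takes closed points to closed points. The induced map of good moduli spaces is proper and injective, hence finite.

By \cite[Proposition 6.4]{Al}, a representable, separated, quasi-finite morphism with these two properties is finite. A finite monomorphism is a closed immersion. As $\mathcal U$ is scheme-theoretically dense in $\mathcal H^{ss}$, it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The stack $\fM$ is a proper Deligne--Mumford stack \cite{HMX,HX,Ko23}. Its members form a bounded family, and by Example \ref{KSB} they are uniformly K-stable with a common constant. By Theorem \ref{thmA} they are all Hilbert stable for one linearisation. Now apply Lemma \ref{quot}.
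\end{proof}

\subsection{Fano varieties}\label{sec:fano}

Let $\fM\to\mathbf M$ be as in Theorem \ref{thmC}. The stack $\fM$ has finite type and $\mathbf M$ is a proper good moduli space \cite{LXZ,Xu}. We write $A(v)$ for the log discrepancy, $S(v)$ for the expected vanishing order of $-K_X$, and $\delta=\inf A/S$. A log Fano pair is K-semistable if and only if $\delta\ge1$ \cite{Xu}.

For a one parameter subgroup $\xi$ of $\Aut(X)$, the Chow weight $\Ch_m(\xi)$ of the product test configuration is a rational function of $m$. Its limit is the Futaki invariant, which is zero for $X\in\fM$. The remaining coefficients of its expansion in $1/m$ are the \emph{higher Futaki invariants}.

By a \emph{degeneration} we mean a test configuration of $X\in\fM$ whose central fibre also lies in $\fM$. If its weights on $R_1$ are $y=(y_i)$, with mean $\bar y$, put $\theta=E-\bar y$. This is the weight of a $\Q$-line bundle on $\fM$. Let
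\[\fM^+=\{X\in\fM:\ \theta\ge0\text{ for every degeneration of }X\}.\]

By the slice theorem \cite{AHR}, $\mathbf M$ has a finite \'etale cover by affine schemes, meaning finitely many \'etale charts, over which $\fM$ has the form $[\Spec\mathcal A/\Gamma]$ with $\Gamma$ reductive. After shrinking, the vector bundle with fibre $R_1$ comes from a representation of $\Gamma$, and $\theta$ from a rational character. So $\fM^+$ is the semistable locus for this character \cite{Ki}. It is open, and has a good moduli space projective over $\mathbf M$.

In a chart, a degeneration is given by a point $x$ and a cocharacter of a fixed maximal torus of $\Gamma$ for which $x$ has a limit. Embed $\Spec\mathcal A$ in a representation. These cocharacters then form a rational polyhedral cone, determined by which weights occur in $x$. Only finitely many cones arise.

Let $\T$ be a maximal torus of $\Aut(X)$, and let $\alpha_i$ be its weights on $R_1$. For a vector $y$ indexed in the same way, put
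\[\norm y_\T=\min_{\xi,\,b}\ \max_i|y_i-\langle\alpha_i,\xi\rangle-b|.\]
By duality this is the maximum of $\sum u_iy_i$ over all $u$ with $\sum|u_i|\le1$, $\sum u_i=0$ and $\sum u_i\alpha_i=0$.

\begin{lem}\label{margin}
For $r$ large and divisible there is a $c$, with $0<c\le1/h(1)$, such that for every closed point $X$ of $\fM^+$:
\begin{itemize}
\item[(a)] the higher Futaki invariants of $X$ vanish;
\item[(b)] every $\T$-equivariant degeneration satisfies $\theta\ge c\norm y_\T$.
\end{itemize}
\end{lem}

\begin{proof}
In a chart, conjugate $\T$ into the fixed maximal torus. It is then the identity component of the stabiliser of $x$ in that torus. So there are finitely many possibilities for $\T$, and the fixed locus of each has finitely many components.

Hence, as $X$ ranges over $\fM$, the Chow weights of $-mK_X$ restricted to $\T$ give only finitely many vector-valued rational functions of $m$. Choose $r$ beyond the zeros of those which are not identically zero. For $X\in\fM^+$ we have $\theta(\pm\xi)\ge0$ for all $\xi$ in $\T$. So the function vanishes at $r$, and therefore identically. This proves (a).

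For (b), note that $\theta$ is linear and nonnegative on the cone of $x$. Suppose it vanishes on a cocharacter in this cone. The limit then lies in $\fM^+$, and so is isomorphic to $X$ because $X$ is closed. Its automorphism group contains the cocharacter and the maximal torus $\T$, and these commute. So the cocharacter lies in $\T$, and $\norm y_\T=0$.

Thus $\theta\ge c\norm y_\T$ on a finite set of generators of the cone, for some $c>0$. Since $\norm\cdot_\T$ is a seminorm, the inequality holds on the whole cone. There are finitely many cones, so $c$ is uniform.
\end{proof}

\begin{lem}\label{logss}
There is a rational $\epsilon_0>0$ with the following property. Let $X$ be a closed point of $\fM^+$, and let $s_i$ be a basis of $\T$-eigenvectors of $R_1$. Let $u$ be rational, with $\sum|u_i|\le c$, $\sum u_i=0$ and $\sum u_i\alpha_i=0$. Put
\[D=\frac1r\sum_i\Big(\frac1{h(1)}+u_i\Big)\operatorname{div}(s_i)\ \sim_\Q\ -K_X.\]
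Then $(X,\epsilon_0D)$ is K-semistable.
\end{lem}

\begin{proof}
We have $v(D)\le dS(v)\le dA(v)$. So for small $\epsilon_0$ the pair is log Fano, with $\delta(X,\epsilon_0D)\ge1-d\epsilon_0$.

Suppose that $\delta(X,\epsilon_0D)<1$. By \cite[Theorem 1.2]{LXZ} and \cite{BHLLX}, this threshold is computed by a $\T$-invariant divisorial valuation $v$; see also the introduction to \cite{Zh}. By \cite{BLZ}, $v$ induces a special test configuration whose central fibre $(X_0,\epsilon_0D_0)$ has the same threshold. Then $X_0$ is a $\Q$-Fano variety of the same volume as $X$, and
\[\delta(X_0)\ge(1-\epsilon_0)(1-d\epsilon_0).\]
The $\Q$-Fano varieties of this volume with $\delta\ge\frac12$ are bounded \cite{Ji}, and $\min(\delta,1)$ takes finitely many values on them \cite{BLX}. So if $\epsilon_0$ is small enough, depending only on $\fM$, then $X_0$ is K-semistable.

We therefore have a $\T$-equivariant degeneration. Its Futaki invariant $A(v)-S(v)$ is zero, as $X_0$ is K-semistable. The inequality $A(v)-\epsilon_0v(D)<(1-\epsilon_0)S(v)$ becomes $S(v)<v(D)$.

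The weights $y_i$ of the degeneration are the jumping numbers of $v$ on $R_1$, and $E=rS(v)$. Within each weight space of $\T$ they can be ordered so that $v(s_i)\le y_i$. Thus
\[E<r\,v(D)\le\bar y+\sum u_iy_i\le\bar y+c\norm y_\T,\]
contradicting Lemma \ref{margin}(b).
\end{proof}

\begin{prop}\label{poly}
Let $0<\epsilon\le\min(\epsilon_0/(2r),1/4)$. There is an $\ell$ such that, for $1\ll k_1\ll\dots\ll k_\ell$ and $m\gg0$, every closed point of $\fM^+$ is Hilbert polystable in degree $m$.
\end{prop}

\begin{proof}
By Lemma \ref{margin}(a), $\mu$ and $\mu_m$ vanish on $\T$. On one parameter subgroups commuting with $\T$, they are unchanged by adding a rational cocharacter of $\T$.

By Luna's criterion \cite{Lu}, the $G$-orbit of a point fixed by $\T$ in an affine variety is closed if its orbit under the centraliser of $\T$ is closed. So it suffices to prove $\mu_m(\lambda)>0$ when $\lambda$ commutes with $\T$ and does not lie in it.

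Take the $s_i=s_{0i}$ to be $\T$-eigenvectors, and put $y_i=\lambda_{0i}$. After adding a cocharacter of $\T$ we may assume that $\max y_i-\min y_i=2\norm y_\T$. Let $\phi$ be the potential of $\lambda$. By \eqref{reduce} it is enough to bound $\mu(\lambda)$ below by a uniform positive multiple of $\norm\phi_\infty$.

This is clear if $\phi$ is constant. Otherwise apply Theorem \ref{average}, with $\eta$ to be chosen, and arrange that $\inf\phi=\tau$ and $\sup\phi=2\tau$. Write $E=E(\phi)$ and $\theta_0=E-\bar y$. In the first alternative of that theorem, \eqref{muav} gives $\mu(\lambda)\ge\tau-2\epsilon\tau\ge\tau/2$. So assume the second.

\step1 \emph{A valuative inequality.} Choose $u$ as in Lemma \ref{logss} with $\sum u_iy_i=c\norm y_\T$. Since $s_i^{k_1}\in\cF^{k_1y_i}R_{k_1}$, the definition of $\psi$ gives $\psi(v)\ge y_i-v(s_i)-1$. So
\[r\,v(D)\ge\bar y+c\norm y_\T-\psi(v)-1.\]
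Also $v\ge x-m\psi(v)$ on the $x$th step of the filtration of $R_m$ defined by $\psi$. Hence for divisorial or trivial $v$,
\[rS(v)\ge E(\psi)-\psi(v)\ge E-\eta\tau-\psi(v).\]
Both $X$ and $(X,\epsilon_0D)$ are K-semistable. So for $0\le\epsilon'\le\epsilon_0$ we have $A(v)\ge\epsilon'v(D)+(1-\epsilon')S(v)$, and therefore
\[rA(v)+\psi(v)\ \ge\ \rho:=E-\epsilon'\theta_0+\epsilon'c\norm y_\T-\eta\tau-1.\]

\step2 \emph{The Mabuchi functional.} Let $\cZ$ be admissible. The effective divisor $\Theta=K^{\log}_\cZ-K_X$ has coefficient $b_\Gamma A(v_\Gamma)$ along each component $\Gamma$ of $\cZ_0$. So Step 1 says that $r\Theta+(\psi-L)-\rho\cZ_0$ is effective.

Intersect with $\phi^n$, and use $\psi\le\phi$ and $rK_X=-L$. This gives $rK^{\log}_\cZ\cdot\phi^n\ge\rho V-\phi^d$. Since $r\bar S=n$, we obtain $r\mathcal M_\psi(\phi)\ge\rho-E$. By \eqref{muav} and $\tau\ge1/\eta$,
\[\mu(\lambda)\ge2\epsilon\theta_0+\frac{\epsilon'}r\big(c\norm y_\T-\theta_0\big)-3\eta\tau.\]
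Taking $\epsilon'=0$ and $\epsilon'=2r\epsilon$ in turn, we find
\begin{equation}\label{max}
\mu(\lambda)\ge2\epsilon\max\big(\theta_0,\ c\norm y_\T\big)-3\eta\tau.
\end{equation}

\step3 \emph{The sup norm.} For a nonnegative potential $\chi$ on the irreducible variety $X$ we have $\chi^d\ge\chi\cdot L^n=V\sup\chi$. Applied to $\phi-\inf\phi$ this gives $E-\inf\phi\ge\tau/d$. The $s_i$ have no common zero, so $\inf\phi\ge\min y_i$. Therefore
\[\tau/d\le E-\min y_i\le\theta_0+2\norm y_\T.\]
So the maximum in \eqref{max} is at least $c\tau/(4d)$. Choosing $\eta$ small in terms of $\epsilon$, $c$ and $d$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We first check that every $X\in\fM\setminus\fM^+$ is unstable. It has a degeneration with $\theta<0$, which we may take to be one of the fixed generators of one of our cones. There are finitely many possibilities for the weight polynomial of such a degeneration, and its Futaki invariant is zero.

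Its weights on the $W_j$ define a one parameter subgroup $\lambda$ with
\[\mu(\lambda)=2\epsilon\theta+\frac1\ell\sum_{j\ge1}\Ch_{k_j}=2\epsilon\theta+O(1/k_1).\]
For $k_1$ and then $m$ large, $\mu_m(\lambda)<0$ uniformly in $X$.

It follows that $\mathcal H^{ss}$ is the same whether $\mathcal H$ is formed from $\fM$ or from $\fM^+$. The good moduli space of $\fM^+$ is projective over $\mathbf M$, hence proper. So Proposition \ref{poly} and Lemma \ref{quot} give $[\mathcal H^{ss}/G]\cong\fM^+$.

The closed points of $\fM$ are the K-polystable varieties, and their only degenerations are products. By Lemma \ref{margin}(a), such a variety lies in $\fM^+$ if and only if its higher Futaki invariants vanish.

The closed substack $\fM\setminus\fM^+$ has closed image in $\mathbf M$. A point of $\mathbf M$ lies in this image exactly when its K-polystable representative is not in $\fM^+$. Over the complement, $\fM^+$ and $\fM$ agree, and so do their good moduli spaces. This proves the remaining assertions.
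\end{proof}

\end{document}
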